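# Macroscopic dynamics of soliton ensembles beyond integrability: soliton-gas kinetics for generalised KdV–BBM equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carbone, Dutykh and El confirmed numerically that the kinetic equation for solitons describes ensembles of 200 solitons of the integrable KdV equation. We prove that it also describes soliton gases of non-integrable equations, namely the generalised KdV–BBM equations at small amplitude $\varepsilon$. The result holds up to KdV times $\varepsilon^{-2+\sigma}$ for every $\sigma>0$. The number of solitons may be any power of $1/\varepsilon$, and neither low density nor randomness is assumed. For general data, including superposed pulses that radiate, the coarse-grained spectrum and first two moments agree with those of KdV up to a power of $\varepsilon$. We also justify the three-state solution of the shock tube problem, with an error linear in the spectral width of the two gases.

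**Keywords:** soliton gas; kinetic equation; KdV–BBM equation; integrability breaking; hydrodynamic limit

## 1. Introduction

Dense ensembles of solitons have been observed in coastal waters and in wave tanks [1, 2]. They are interpreted through the theory of integrable equations, although such equations model the medium only to leading order in the amplitude. A gas evolves through very many collisions, so the neglected terms have a long time to act.

The kinetic equation for a rarefied Korteweg–de Vries (KdV) gas is due to Zakharov [3], and its finite-density form to El [4]; see also [5]. Carbone, Dutykh and El [6] tested it against simulations of a trial soliton and of a shock tube. Denser gases were simulated in [7]. On the rigorous side there are the Lax–Levermore theory [8] and asymptotics for special deterministic gases [9]. Doyon [10] has defined soliton positions in a KdV gas, leaving the derivation of the kinetic equation for future work. Analogous equations have been derived for the box-ball system [11] and, at small density, for the Toda lattice [12]. All these results use exact integrability, and the effect of breaking it is posed as an open problem in [12].

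For non-integrable equations the evidence known to us is numerical. Dutykh and Pelinovsky [13] compared KdV and KdV–BBM (Benjamin–Bona–Mahony) gases and found similar statistics. Approximation theorems such as [14] compare individual solutions of bounded norm and reach times of order $\ln(1/\varepsilon)$. In general a pointwise comparison with KdV cannot go beyond times $1/\varepsilon$, since soliton speeds change by $O(\varepsilon)$.

Our goal is to prove the kinetic equation for non-integrable gases up to times $\varepsilon^{-2+\sigma}$. The main tool is a stability estimate for the coarse-grained spectrum of a forced KdV equation, which does not require trajectories to stay close. We combine it with Kodama's normal form [15] and with a bound that excludes large waves.

Section 2 states the results. Section 3 treats uniqueness for the kinetic equation and the shock tube. Section 4 analyses the wave field and proves the theorems, and Section 5 concludes.

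## 2. Kinetic equation for a non-integrable soliton gas

### 2.1. Wave equation and initial data

Fix $\beta\ge0$ and a real polynomial $F(U)=3U^2+F_3U^3+\cdots$, and consider
$$U_{t'}-\beta U_{x'x't'}+(U_{x'x'}+F(U))_{x'}=0 .$$
For $\beta=0$ this is a generalised KdV equation. For $\beta>0$ and $F=3U^2$ it is the BBM equation in a moving frame, which has inelastic collisions [16]. Setting $U=\varepsilon u$, $x=\varepsilon^{1/2}x'$, $t=\varepsilon^{3/2}t'$ and $\partial=\partial_x$ gives
$$u_t=-J\partial\big(u_{xx}+F_\varepsilon(u)\big),\qquad J=(1-\nu\partial^2)^{-1},\quad \nu=\beta\varepsilon .\tag{2.1}$$
Here $F_\varepsilon=3u^2+\varepsilon F_3u^3+\varepsilon^2g_\varepsilon(u)$, and $g_\varepsilon$ is a polynomial with bounded coefficients. Smooth solutions continue as long as a high Sobolev norm stays bounded. We write $u^{\rm KdV}$ for the solution of $u_t+6uu_x+u_{xxx}=0$ with the same data.

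Give $\partial^ju$ the weight $j+2$. The KdV integral $H_n=\int((\partial^nu)^2+\cdots)\,dx$ has a density of weight $2n+4$. Let $-\eta_j^2$ and $\psi_j$ be the eigenvalues and normalised eigenfunctions of $-\partial^2-u$, and let $1/a$ be its transmission coefficient. For even $n$ the trace formula [17] reads
$$H_n=4^{n+2}\Big[\sum_j\frac{\eta_j^{2n+3}}{2n+3}+\frac1\pi\int_0^\infty\zeta^{2n+2}\ln|a(\zeta)|\,d\zeta\Big],\qquad |a|\ge1 .\tag{2.2}$$
We take real Schwartz data $u_0^\varepsilon$ such that, for some $A\ge1$,
$$H_n(u_0^\varepsilon)\le C_n\varepsilon^{-A}\quad\text{for every even }n\ge0 .\tag{2.3}$$
This covers all KdV $N$-soliton profiles with $\eta_j\le1$ and $N\le\varepsilon^{-A}$. It also covers data of the type used in [6]: sums of at most $\varepsilon^{-A}$ pulses $2\eta^2\operatorname{sech}^2\eta(x-x_i)$, with uniformly separated centres and $\eta$ in a compact subset of $(0,\infty)$.

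### 2.2. Kinetic equation

Let $X=x/L$ and $T=t/L$. As in [18], we locate solitons by squared eigenfunctions:
$$f^\varepsilon(d\eta;X,T)=\sum_j\psi_j^2(LX,LT)\,\delta_{\eta_j}(d\eta).$$
For (2.1) the $\eta_j$ depend on time. Fix $\eta_-\in(0,1)$, and for a measure $f$ on $[\eta_-,1]$ put
$$\mathcal Kf(\eta)=\int\ln\Big|\frac{\eta+\mu}{\eta-\mu}\Big|\,f(d\mu).$$
The kinetic equation is
$$f_T+(sf)_X=0,\qquad s(\eta)=4\eta^2+\frac1\eta\int\ln\Big|\frac{\eta+\mu}{\eta-\mu}\Big|\,[s(\eta)-s(\mu)]\,f(d\mu).\tag{2.4}$$
We call a distributional solution *admissible* if:

- $f\ge0$ is weakly continuous in $T$, and $s$ is bounded and Borel;
- for almost every $(X,T)$, the second equation and the bound $\mathcal Kf(\eta)\le\eta$ hold at all $\eta\in[\eta_-,1]$.

Equality in this bound, which corresponds to a soliton condensate, is allowed.

### 2.3. Main results

Let $G(x;z)$ be the diagonal of the kernel of $(-\partial^2-u-z)^{-1}$. It is the Stieltjes transform of the local spectral measure. Fix $\sigma\in(0,1)$ and let
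$$\varepsilon^{-\sigma}\le L=L(\varepsilon)\le\varepsilon^{-2+\sigma}.$$

**Theorem 1.** *There is $c=c(\sigma)>0$ with the following property. Assume (2.3), and fix $R\ge1$ and $z\notin\mathbb R$. For small $\varepsilon$ the solution of (2.1) exists for $0\le t\le RL$, and*
$$\sup_{|x|\le RL,\ 0\le t\le RL}\ \frac1L\Big|\int_0^x\big(\mathcal O[u]-\mathcal O[u^{\rm KdV}]\big)\Big|\le C\varepsilon^{c}$$
*for each of the observables $\mathcal O[u]=G(\cdot\,;z)$, $u$ and $u^2$.*

**Theorem 2.** *Let $u_0^\varepsilon$ be KdV $N$-soliton profiles with $N\le\varepsilon^{-A}$, $\eta_j\in[\eta_-,1]$ and arbitrary phases. Suppose that $f^\varepsilon|_{T=0}\to f_0$ vaguely, as always happens along a subsequence. Then (2.4) has exactly one admissible solution $f$ with initial value $f_0$. For every $T\ge0$, the solution of (2.1) satisfies $f^\varepsilon\to f$ vaguely in $(\eta,X)\in(0,\infty)\times\mathbb R$. Moreover, after integration over any bounded $X$-interval,*
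$$u(LX,LT)\to4\int\eta\,f(d\eta),\qquad u^2(LX,LT)\to\frac{16}3\int\eta^3f(d\eta).$$

## 3. Solutions of the kinetic equation

### 3.1. Uniqueness

The proof uses the coordinate that straightens the characteristics [19], and the positivity of $\mathcal K$ exploited in [8, 20].

**Lemma 1.** *Admissible solutions with the same initial value coincide.*

*Proof.* Let $V$ bound $|s|$ for both solutions. For either one, define a signed measure $\mathfrak n(X,T)$ by
$$\mathfrak n_X=f,\qquad \mathfrak n_T=-sf,\qquad \mathfrak n(0,0)=0 .$$
Since $\mathcal Kf\le\eta$, it is Lipschitz in total variation, and $\mathcal K|\mathfrak n|\lesssim|X|+T$. Put $Y=\eta X-4\eta^3T-\mathcal K\mathfrak n$. Admissibility says that $Y_X\ge0$ and $Y_T+sY_X=0$.

Take the triangle with apex $(X_0,T_0)$ and base $[X_0-VT_0,X_0+VT_0]$ at $T=0$. Along each side, traversed from left to right, $\mathfrak n$ and $Y$ are non-decreasing. For any test function $\chi(\eta,y)$ we claim that
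$$\oint\!\int\chi(\eta,Y)\,d\mathfrak n=0 .$$
Indeed, truncate the kernel of $\mathcal K$ at height $l$, which makes it Lipschitz, and let $Y^l$ be the resulting function. Green's formula turns the contour integral with $Y^l$ into
$$\pm\iiint\chi_y(\eta,Y^l)\,(Y^l_T+sY^l_X)\,f(d\eta)\,dX\,dT .$$
The integrand is bounded and tends to zero at every $\eta$, while $Y^l\to Y$ pointwise. Dominated convergence proves the claim.

Hence the image under $(\eta,Y)$ of the positive measure $d\mathfrak n$ on the two upper sides equals the image $\Pi$ of $d\mathfrak n$ on the base. The measure $\Pi$ depends only on $f_0$. Now evaluate $Y$ and $\mathfrak n$ at the apex. By monotonicity, the image of the left side lies between $\Pi|_{y<Y(\eta)}$ and $\Pi|_{y\le Y(\eta)}$. Its $\eta$-marginal is $\mathfrak n-\mathfrak n(X_0-VT_0,0)$.

For two solutions this gives $(Y-\tilde Y)(\mathfrak n-\tilde{\mathfrak n})\ge0$, and therefore
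$$\int\mathcal K(\mathfrak n-\tilde{\mathfrak n})\,d(\mathfrak n-\tilde{\mathfrak n})\le0 .$$
The kernel of $\mathcal K$ is the Green function of a half-plane, so it is strictly positive definite on signed measures of finite energy. Thus $\mathfrak n=\tilde{\mathfrak n}$. ∎

### 3.2. Shock tube problem

Suppose that $f_0$ in Theorem 2 consists of two uniform gases. The left one has density $f_{10}>0$ and spectrum in $|\eta-\eta_1|\le d$. The right one has density $f_{20}>0$ and spectrum in $|\eta-\eta_2|\le d$. Here $\eta_1>\eta_2$ are fixed and $d$ is small. Put
$$\alpha_i=\frac1{\eta_i}\ln\frac{\eta_1+\eta_2}{\eta_1-\eta_2}.$$

By Lemma 1 the solution depends only on $\xi=X/T$. Section 4.6 bounds $|s|$ by an absolute constant, so the spectrum stays in the two bands. Let $f_i$ and $j_i$ be the integrals of $f$ and $sf$ over band $i$. Admissibility gives $f_i\le\eta_i/\ln(\eta_i/d)$, so all products $\alpha_if_l$ are below $1/2$. The conservation law gives
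$$\mathfrak n_1:=\int_\xi^\infty f_1=j_1-\xi f_1,\qquad \mathfrak n_2:=\int_{-\infty}^\xi f_2=\xi f_2-j_2 .$$

Integrate the second equation in (2.4) against $\eta f$ over band 1. The singular self-interaction cancels by antisymmetry. With $y=4\eta_1^2-\xi+\alpha_1\mathfrak n_2$, what remains is
$$\mathfrak n_1y'-\mathfrak n_1'y=O(d)\,|\mathfrak n_1'| .$$
Divide by $\mathfrak n_1^2$ and integrate from $-\infty$, where $y/\mathfrak n_1\to1/f_{10}$. This gives $y=\mathfrak n_1/f_{10}+O(d)$ while $\mathfrak n_1>0$. Afterwards $\mathfrak n_1=0$ and $y$ decreases. The same argument applies to band 2, so
$$\mathfrak n_1=f_{10}(4\eta_1^2-\xi+\alpha_1\mathfrak n_2)_++O(d),\qquad \mathfrak n_2=f_{20}(\xi-4\eta_2^2+\alpha_2\mathfrak n_1)_++O(d).$$
Without the error terms this is a contraction, and its fixed point is piecewise linear in $\xi$. Computing the slopes and corners proves the following.

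**Corollary.** *The limiting cumulative densities $\mathfrak n_1,\mathfrak n_2$ for (2.1) are uniformly within $O(d)$ of those of the three-state solution with middle state*
$$f_{1c}=\frac{f_{10}(1-\alpha_1f_{20})}{1-\alpha_1\alpha_2f_{10}f_{20}},\qquad f_{2c}=\frac{f_{20}(1-\alpha_2f_{10})}{1-\alpha_1\alpha_2f_{10}f_{20}}$$
*and edge speeds*
$$c^-=4\,\frac{\eta_2^2-\alpha_2f_{10}\eta_1^2}{1-\alpha_2f_{10}},\qquad c^+=4\,\frac{\eta_1^2-\alpha_1f_{20}\eta_2^2}{1-\alpha_1f_{20}} .$$

This is the solution studied in [5, 6]; the indices of $\alpha_{1,2}$ are interchanged in the formulas for $f_{ic}$ in the arXiv version of [6]. The speeds $c^\pm$ are given by the trial-soliton formula of [6].

## 4. Analysis of the wave field

### 4.1. Method

**Weyl functions.** Let $v$ be real, smooth and bounded. Let $z=\lambda+i\delta$ with $\delta>0$, and $\kappa=\sqrt{-z}$ with $\operatorname{Re}\kappa>0$. Let $\psi_\pm$ solve $-\psi''-v\psi=z\psi$ and be square integrable near $\pm\infty$. Put
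$$m_\pm=\frac{\psi_\pm'}{\psi_\pm},\qquad w=\frac{m_--m_+}2=\frac1{2G},\qquad b=m_++m_-,$$
$$\rho_\pm=\frac{|\psi_\pm(x)|^2}{\big|\int_x^{\pm\infty}|\psi_\pm|^2\big|}=\frac{\pm\delta}{\operatorname{Im}m_\pm}.$$

On an interval of length $1/k$ where $\int|v+z|\lesssim k$, every solution obeys $|\psi|^2+k^{-2}|\psi'|^2\lesssim k\int|\psi|^2$. So if $k\ge1$ and $|v|,|z|\le2k^2$, then
$$\rho_\pm\lesssim k,\qquad |G|\lesssim \frac k\delta,\qquad \rho_\pm|m_\pm|^2\lesssim k^3\min\Big(1,\int_{x-1}^{x+1}\rho_\pm\Big).\tag{4.1}$$
The spectral representation of $G$ and the bound $G(x;-3k^2)\le1/(2k)$ also give
$$\int_{-2k^2}^{2k^2}|G(x;\lambda+i\delta)|\,d\lambda\lesssim k\ln(2+k^2/\delta).\tag{4.2}$$

**Time dependence.** Let
$$K_3=v_{xxx}+6vv_x,\qquad K_5=\partial^5v+10vv_{xxx}+20v_xv_{xx}+30v^2v_x,$$
$$c_3=2v-4z,\qquad c_5=2v_{xx}+6v^2-8zv+16z^2 .$$
Then $K_j=\frac12c_j'''+2(v+z)c_j'+v'c_j$. Suppose that $v_t+K_3+\nu K_5=r$. By the Riccati equation $m'+m^2=-v-z$, the function $\partial_tm_\pm$ is the unique bounded solution of $\dot m'+2m_\pm\dot m=-v_t$. Therefore
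$$\partial_tm_\pm=\big(\tfrac12c'-cm_\pm\big)'+O(\|r\|_\infty/\rho_\pm),\qquad c=c_3+\nu c_5 .\tag{4.3}$$

The resulting conservation law for $w$ is classical (see [21, 22]), and $\rho_\pm$ appear in Kotani's formula for the Lyapunov exponent [23]. We use them to build two real potentials $S$ and $Q$:
$$W=\int_0^xw(y,t)\,dy-\int_0^t(c_3w)(0,t')\,dt',\qquad Z=-W_z-\tfrac12Gb_z,$$
$$S=4\operatorname{Re}W+\ln(\rho_+/\rho_-),\qquad Q=\operatorname{Im}Z .$$

**Lemma 2.** *If $\nu=0$ and $r=0$, then*
$$S_x=\rho_++\rho_-,\qquad S_t=\sum_\pm\rho_\pm\big(2v+8\lambda+4|m_\pm|^2\big),\tag{4.4}$$
$$Z_x=G,\qquad Z_t=G(2v+8z+4m_+m_-)=(6v+12z)G+2G''.\tag{4.5}$$
*Consequently, with $\theta=\delta|G|^2/(\rho_+\rho_-)>0$,*
$$Q_x=\theta S_x,\qquad Q_t=\theta S_t+8\delta\operatorname{Re}G .\tag{4.6}$$

*Proof.* Taking imaginary parts of the Riccati equation and of (4.3) gives, for $m=m_\pm$,
$$2\operatorname{Re}m+\partial_x\ln|\operatorname{Im}m|=-\frac{\delta}{\operatorname{Im}m},$$
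$$-2\operatorname{Re}(c_3m)+\partial_t\ln|\operatorname{Im}m|=-2v_x-\frac{\delta\,(2v+8\lambda+4|m|^2)}{\operatorname{Im}m}.$$
Since $W_t=-c_3w$, subtracting the equations for $m_+$ from those for $m_-$ gives (4.4).

Next, $G'=bG$ and $b'=-2(v+z)-\frac12b^2-2w^2$. Hence $(Gb_z)'=-2G-2w_z$, so $Z_x=G$. From $G_t=c_3'G-c_3G'$ and $b_t=(c_3'-c_3b)'$ we get $(Gb_z)_t=-c_3(Gb_z)'+4Gb'$. Thus $Z_t=-4w-c_3G-2Gb'$, which is (4.5).

Finally, $G=1/(m_--m_+)$ gives $\operatorname{Im}G=\theta(\rho_++\rho_-)$ and $\operatorname{Im}(Gm_+m_-)=\theta\sum_\pm\rho_\pm|m_\pm|^2$. This proves (4.6). ∎

By (4.2), the last term in (4.6) is small after integration over $\lambda$. So $Q$ is nearly constant along the level curves of $S$. This is the microscopic form of the second equation in (2.4).

### 4.2. Stability of the coarse-grained spectrum

Let $k$ be large, $\vartheta=k^{-C_0}$ and $L\ge1/\vartheta$. On $0\le t\le RL$ we consider smooth solutions, with bounded derivatives, of
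$$v_t+K_3+\nu K_5=r,\qquad \|v(t)\|_{C^{n_0}}\le k^{c_0},\quad|\nu|\le\vartheta,\quad|r|\le\vartheta/L .\tag{4.7}$$
Write $v\approx\tilde v$ if some diffeomorphism $y$ of $\mathbb R$ satisfies
$$|y(0)|\le\vartheta L,\qquad |y'-1|\le\vartheta,\qquad |v\circ y-\tilde v|\le\vartheta .$$

**Proposition 1.** *There are absolute constants $n_0,c_0,C_0>0$ such that the following holds for $k\ge k_0(R)$. Let $v_1,v_2$ each satisfy (4.7), with their own $\nu$ and $r$, and let $v_1(0)\approx v_2(0)$. Then for $|x|\le RL$, $0\le t\le RL$, $|z|\le k$ and $\operatorname{Im}z\ge1/k$,*
$$\Big|\int_0^x(G_1-G_2)\Big|\lesssim_R\frac{Lk^{-1/2}}{\operatorname{Im}z},\qquad\Big|\int_0^x(v_1-v_2)\Big|+\Big|\int_0^x(v_1^2-v_2^2)\Big|\lesssim_R Lk^{-1/8}.$$

*Proof.* The exponents $C$ below are absolute and do not depend on $C_0$, which is chosen last. Let $\Omega=\{|z|\le k^2,\ \operatorname{Im}z\ge k^{-20}\}$.

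*Step 1: error terms.* By (4.1) and Cauchy's estimate, the quantities $m_\pm$, $\partial_zm_\pm$, $1/\rho_\pm$, $G$ and $\theta$ are $O(k^C)$ on $\Omega$. By (4.3), the formulas for time derivatives in Lemma 2 hold up to $O(k^C\vartheta(1+|x|/L))$. Those for space derivatives remain exact.

For two potentials,
$$m_\pm-\tilde m_\pm=\frac1{\psi_\pm\tilde\psi_\pm}\int_x^{\pm\infty}(v-\tilde v)\psi_\pm\tilde\psi_\pm .$$
The tail integrals of $|\psi_\pm|^2$ decay at the rate $\rho_\pm\ge k^{-C}$. If $v\approx\tilde v$, then $|v(y(x)+x')-\tilde v(x+x')|\le k\vartheta(1+|x'|)$. Hence $m_\pm(y(x))-\tilde m_\pm(x)=O(k^C\vartheta)$, and
$$\int_0^x(w-\tilde w),\quad\int_0^x(G-\tilde G)\ =\ O\big(k^C\vartheta(L+|x|)\big).\tag{4.8}$$
In particular $S_1-S_2$ and $Q_1-Q_2$ are $O(k^C\vartheta L)$ at $t=0$ for $|x|\le k^4L$.

*Step 2: finite speed.* Fix $|x_0|\le RL$, $t_0\le RL$ and $z=\lambda+i\delta\in\Omega$ with $\delta=k^{-20}$. Let $\bar S=S*\frac12e^{-|x|}$. By (4.1) and (4.4),
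$$|\bar S-S|\lesssim k,\qquad|\bar S_t|\lesssim k^3\bar S_x\qquad(|x|\le k^4L).$$
Here the lower bound $S_x\ge k^{-C}$ absorbs the error from Step 1. We may therefore follow the level curves of $\bar S_1$ and $\bar S_2$ back to $t=0$ and compare them there. For some $D\lesssim_Rk^3L$ this gives
$$S_i(x_0-D,t)\le S_j(x_0,t_0)\le S_i(x_0+D,t)\qquad(i,j\in\{1,2\},\ 0\le t\le t_0).\tag{4.9}$$

*Step 3: an area estimate.* Since $S_i$ increases in $x$, we can write $Q_i=\Phi_i(S_i,t)$. By (4.6), $\Phi_i$ increases in its first argument with slope $O(k^C)$, and
$$\partial_t\Phi_i=8\delta\operatorname{Re}G_i+O(k^C\vartheta)\qquad\text{for }|x-x_0|\le D .$$
Let $\Delta S$ and $\Delta Q$ be the differences between the two solutions at $(x_0,t_0)$. Let $I$ be the interval between the two values of $S$. If $\Delta S\,\Delta Q<0$, monotonicity forces $|\Phi_1-\Phi_2|\ge|\Delta Q|$ on $I$ at time $t_0$. Integrate over $I$ and go back to $t=0$, using (4.9) and Step 1:
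$$(-\Delta S\,\Delta Q)_+\le8\delta\sum_i\int_0^{t_0}\!\!\int_{x_0-D}^{x_0+D}|G_i|\,\partial_xS_i\,dx\,dt+O(k^C\vartheta L^2).$$
By (4.1) and (4.2), the integral of the right side over $\lambda$ is $O(\delta k^5\ln k\cdot L^2)$.

The function $h(z)=L^{-1}\operatorname{Re}(W_1-W_2)(x_0,t_0;z)$ is harmonic. It satisfies $\Delta S=4Lh+O(k^C)$ and $\Delta Q=L\,\partial_\delta h+O(k^C)$, and both $h$ and $\nabla h$ are $O(k^C)$. So along the straight part of $\partial\Omega$,
$$\int(-h\,\partial_\delta h)_+\,d\lambda\le k^{-14}.\tag{4.10}$$

*Step 4: the arc $|z|=k^2$.* Put $M=k^{c_0}$. The WKB recursion gives
$$p=\kappa+\sum_{j=1}^{50}p_j\kappa^{1-2j},\qquad p_1=-v/2,$$
with real differential polynomials $p_j$. It is chosen so that $p^{-1/2}\exp(\mp\int p)$ solve the Schrödinger equation for a potential $v+e$ with $e=O(M^Ck^{-100})$.

For odd $j$ we have $|\operatorname{Re}\kappa^{-j}|\le j|\kappa|^{-j-1}\operatorname{Re}\kappa$. Hence $\operatorname{Re}p\ge\frac12\operatorname{Re}\kappa\gtrsim k^{-21}$ if $c_0$ is small. The Green function of $v+e$ therefore has diagonal $1/(2p)$, and its $L^2$ norm in one variable is $O(k^{10})$. The corresponding norm for $v$ is $(\operatorname{Im}G/\operatorname{Im}z)^{1/2}\lesssim k^{21}$. The resolvent identity now gives $G=1/(2p)+O(M^Ck^{-69})$. Consequently
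$$w=\kappa+O(M^C/k),\qquad c_3w=4\kappa^3+O(M^C/k).$$
For small $c_0$ it follows that $|h|\le h_0:=C_Rk^{-1/2}$ on the arc.

*Step 5: the interior.* The function $h_+=(|h|-h_0)_+$ vanishes on the arc. Green's formula and (4.10) give $\|\nabla h_+\|_{L^2(\Omega)}\le k^{-7}$. Poincaré's inequality on vertical segments then gives $\|h_+\|_{L^2(\Omega)}\le k^{-5}$. Since $h_+$ is subharmonic, $|h|\le2h_0$ at distance at least $1/(4k)$ from $\partial\Omega$.

The gradient estimate for harmonic functions yields $|\partial_z(W_1-W_2)|\lesssim Lh_0/\operatorname{Im}z$ in the stated range of $z$. The first claim follows from $\int_0^xG=Z(x,t)-Z(0,t)$ and $Z=-W_z+O(k^C)$.

For the second claim use the standard expansion along the imaginary axis,
$$G=\frac1{2\kappa}+\frac v{4\kappa^3}+\frac{v_{xx}+3v^2}{16\kappa^5}+O(M^C|\kappa|^{-7}).\tag{4.11}$$
Apply the first claim at $z=ik^{1/7}$ and $z=4ik^{1/7}$, and solve for the two coefficients. Both integrals are $O(LM^Ck^{-1/7})$. ∎

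### 4.3. Normal form

Put $K_*=\partial\big(\beta\partial^2(u_{xx}+3u^2)+F_3u^3\big)$. Since $J=1+\nu J\partial^2$, equation (2.1) has the two exact forms
$$u_t=-K_3-\varepsilon JR_1=-K_3-\varepsilon K_*-\varepsilon^2JR_2,\tag{4.12}$$
where $R_1=K_*+\varepsilon\partial g_\varepsilon$ and $R_2=\beta\partial^2K_*+\partial g_\varepsilon$.

We recall Kodama's calculation [15]. Let $u$ solve KdV, and let $\varphi_x=u$ and $\varphi_t=-u_{xx}-3u^2$. The linearised operator $\mathcal L\Xi=\Xi_t+\Xi_{xxx}+6(u\Xi)_x$ satisfies
$$\mathcal L(u^2)=6u_xu_{xx}+6u^2u_x,\qquad\mathcal L(u_{xx})=-12u_xu_{xx},$$
$$\mathcal L(u_x\varphi)=3uu_{xxx}+3u_xu_{xx}+3u^2u_x .$$
Therefore
$$\mathcal L\Xi=K_*-\beta K_5\quad\text{for}\quad\Xi=A_1u^2+A_2u_{xx}+A_3u_x\varphi,\tag{4.13}$$
with $A_1=(3F_3-26\beta)/6$, $A_2=(3F_3-28\beta)/12$ and $A_3=-4\beta/3$.

### 4.4. Absence of large waves

The total energy is a large power of $1/\varepsilon$, so we must show that it does not focus.

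**Proposition 2.** *Assume (2.3). For every $j$ and every $\gamma>0$, if $\varepsilon$ is small then the solution of (2.1) exists on $[0,RL]$ and satisfies $\|u(t)\|_{C^j}\le\varepsilon^{-\gamma}$.*

Let $n$ be large and even, and put
$$E=1+\|u\|_2^2+\|u\|_{n+2}^{n+2}+\|\partial^nu\|_2^2,\qquad\Lambda=E^{1/(2n+3)}.$$
In this subsection implied constants may depend on $n$, but exponents $C$ do not.

Put $p_j=(2n+4)/(j+2)$. For $j<n$, the Gagliardo–Nirenberg inequalities and scaling give
$$\|\partial^ju\|_p^p\lesssim E\quad(2\le p\le p_j),\qquad\|\partial^ju\|_p\lesssim\Lambda^{j+2-1/p}\quad(p_j\le p\le\infty).\tag{4.14}$$
Call a quantity *tame* if it is $O(\Lambda^CE_+)$, where $E_+=E+\nu\|\partial^{n+1}u\|_2^2$. By Hölder's inequality, the integral of a monomial is tame if it has at least two factors, all of order at most $n$, and weight at most $2n+C$. Inserting $J$ does not affect this, since $J$ is bounded on every $L^p$.

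We first show that $H_n$ controls $E$ almost linearly. Related higher-order sum rules on the unit circle are studied in [24].

**Lemma 3.** $E\lesssim\Lambda^2(1+H_0+H_n)$.

*Proof.* By density we may take $u$ Schwartz. For $K\ge1$ put $\omega(\zeta)=\zeta^{2n}/(K^{2n}+\zeta^{2n})$ and
$$\Psi(u)=16\Big[\sum_j\int_0^{\eta_j}\zeta^2\omega\,d\zeta+\frac1\pi\int_0^\infty\zeta^2\omega\ln|a|\,d\zeta\Big].$$
By (2.2), $0\le\Psi\le K^{-2n}H_n$. Expand in partial fractions:
$$\zeta^2(1-\omega)=K^4\sum_{l=1}^n\frac{d_l}{\zeta^2-z_l},\qquad z_l=K^2e^{i\pi(2l-1)/n}.$$
The $d_l$ do not depend on $K$. Because $n$ is even, no $z_l$ is real and $\omega(i\zeta)=\omega(\zeta)$. The dispersion formula [17]
$$\ln a(i\kappa)=\sum_j\ln\frac{\kappa-\eta_j}{\kappa+\eta_j}+\frac{2\kappa}\pi\int_0^\infty\frac{\ln|a(\zeta)|}{\zeta^2+\kappa^2}\,d\zeta$$
then gives $\Psi=\|u\|_2^2-8K^4\sum_ld_l\kappa_l^{-1}\ln a(i\kappa_l)$, where $\kappa_l=\sqrt{-z_l}$. The variational derivative of $\ln a$ is $-G$, so
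$$\phi:=\nabla\Psi=2u+8K^4\sum_ld_l\kappa_l^{-1}G(\cdot\,;z_l).$$
This is a real Schwartz function, since $\sum_l d_l/z_l=0$.

Let $\mathcal Mu$ be the Hardy–Littlewood maximal function. The proof of (4.1) applies at the point $x$ with $k^2=K^2+\mathcal Mu(x)$. It gives $|G(x;z_l)|\lesssim k/K^2$, and so
$$|\phi-2u|\lesssim K(K^2+\mathcal Mu)^{1/2}.\tag{4.15}$$

The second variation of $\ln a$ has kernel $-G(x,y)^2$, and $\int|G(x,y)|^2dy=\operatorname{Im}G/\operatorname{Im}z$. Let $K\lesssim\Lambda$, so that $\|u\|_\infty+\|\phi\|_\infty\lesssim\Lambda^2$. By Schur's test, the Hessian of $\Psi$ has $L^2$ operator norm $O(\Lambda)$ on the segment $u-\tau\phi$, $0\le\tau\le1$. Take $\tau$ to be a small multiple of $1/\Lambda$. The inequality $\Psi(u-\tau\phi)\ge0$ then yields
$$\|\phi\|_2^2\lesssim\Lambda\Psi(u)\le\Lambda K^{-2n}H_n .$$

Choose $\theta_0>0$ such that $\theta_0\mathcal M$ has norm at most $\frac12$ on $L^{n+2}$, and put $u_*=(|u|-\theta_0\mathcal Mu)_+$. By (4.15), $u_*\le|\phi|+C_nK^2$. Hence
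$$|\{u_*>2C_nK^2\}|\lesssim\Lambda K^{-2n-4}H_n .$$
Sum over dyadic $K\lesssim\Lambda$, and use $H_0$ where $u_*\le2C_n$. This gives
$$\|u\|_{n+2}^{n+2}\lesssim\|u_*\|_{n+2}^{n+2}\lesssim\Lambda^2(H_0+H_n).$$
Finally, by Gagliardo–Nirenberg the non-quadratic terms of $H_n$ total at most $\frac12\|\partial^nu\|_2^2+C_n\|u\|_{n+2}^{n+2}$. ∎

*Proof of Proposition 2.* We correct $H_n$ twice. The second correction removes a loss of derivatives, in the spirit of the modified energies of [25].

*Step 1: removing the order $\varepsilon$.* Let $H^{(1)}=\int\nabla H_n\cdot\Xi$. Since $u_x\nabla H_n$ is a total derivative, integration by parts removes $\varphi$. So $H^{(1)}$ has a local density of weight $2n+6$.

Along KdV, $\nabla H_n$ solves the adjoint linearised equation. Also $\int\nabla H_n\cdot K_5=0$. By (4.13), the derivative of $H^{(1)}$ along KdV is therefore $\int\nabla H_n\cdot K_*$.

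Add a multiple of $H_{n+1}$ to $H^{(1)}$ so that its quadratic part becomes $\beta\|\partial^{n+1}u\|_2^2$. Its other terms contain at most $2n$ derivatives and are tame. Along (2.1), formula (4.12) gives
$$\frac d{dt}(H_n+\varepsilon H^{(1)})=-\varepsilon^2\int\big(\nabla H_n\cdot JR_2+\nabla H^{(1)}\cdot JR_1\big).\tag{4.16}$$

*Step 2: the terms that are not tame.* Put $u_n=\partial^nu$. Using Weyl quantisation, define
$$q_j[B,\tau]=\big\langle u_n,\operatorname{Op}\big(B(x)\,\xi^j\,\tau(\nu\xi^2)\big)u_n\big\rangle,$$
where $\tau(y)$ is a real rational function bounded on $[0,\infty)$. These symbols have order $j$ uniformly in $\nu\le1$. The symbolic calculus below needs a fixed number of derivatives of the coefficients, so its constants are $O(\Lambda^C)$. In particular $q_0$ and $\nu q_2$ are tame.

The integral in (4.16) is a sum of terms $\int P\cdot JP'$, with $P$ a monomial of a gradient and $P'$ a monomial of $R_1$ or $R_2$. The quadratic terms vanish by skew-symmetry. In each other term, integrate derivatives off the highest factor until its order is at most $n$, or until a second factor reaches order $n$. In the first case the term is tame.

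In the second case the second factor lies in $P'$, because a nonlinear $P$ contains at most $2n$ derivatives. The term is then $\pm\langle u_n,\partial^iBJB'u_n\rangle$, where $i\le5$ and $B,B'$ are monomials of bounded weight. Expand its Weyl symbol. Odd powers of $\xi$ contribute nothing, and terms of order at most zero are tame.

The terms containing $g_\varepsilon$ have at most $2n+1$ derivatives, or else $2n+3$ derivatives and a factor $\nu$. They are therefore tame. All other terms have weight $2n+11$, which fixes the possible coefficients. Thus the right side of (4.16) equals
$$\varepsilon^2\big(q_4[u_x,\tau_1]+q_2[u_{xxx},\tau_2]+q_2[uu_x,\tau_3]+\text{tame}\big),\tag{4.17}$$
and $\tau_1(y)=O(1/(1+y))$ because of the factor $J$. If $\beta=0$, no term has more than $2n+1$ derivatives. Then only tame terms occur, and Step 3 is not needed.

*Step 3: cancelling them when $\beta>0$.* Now $\varepsilon q_2$ is tame. We have
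$$\partial_tu_n=-J\partial^3u_n-J\partial^{n+1}F_\varepsilon(u).$$
The linear part has group velocity $-\xi^2\tau_0(\nu\xi^2)$, where $\tau_0(y)=(3+y)/(1+y)^2$. By Leibniz's rule and (4.14),
$$\partial^{n+1}F_\varepsilon(u)=F_\varepsilon'\,\partial u_n+(n+1)(F_\varepsilon')_x\,u_n+B_0\,\partial^{n-1}u+O_{H^2}(\Lambda^CE^{1/2}).$$
Here $B_0$ has bounded weight and $F'_\varepsilon=6u+O(\varepsilon\Lambda^C)$. For $B\in\{u,u^2,u_{xx}\}$ the symbolic calculus gives, up to tame terms,
$$\frac d{dt}q_0[B,\tau]=-q_2[B_x,\tau_0\tau],$$
$$\frac d{dt}q_2[B,\tau]=-q_4[B_x,\tau_0\tau]+q_2[B_t,\tau]+q_2[B_{xxx},\cdot\,]+q_2[uB_x,\cdot\,]+q_2[u_xB,\cdot\,].$$
Dots stand for bounded rational functions. The contribution of $B_0$ is tame because, as a quadratic form in $\partial^{n-1}u$, it has order at most three and its third-order symbol is odd.

Add $\varepsilon^2q_2[u,\tau_1/\tau_0]$ to the energy; the quotient $\tau_1/\tau_0$ is bounded. This cancels the $q_4$ term in (4.17). Since $u_t=-u_{xxx}-6uu_x+O(\varepsilon\Lambda^C)$, the remaining terms that are not tame have the form $\varepsilon^2q_2[B_x,\tau]$ with $B=u_{xx}$ or $B=u^2$. Each is cancelled, up to $\varepsilon^2$ times tame terms, by adding
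$$\varepsilon^2\big(q_0[B,\hat\tau]+\nu q_2[B,\hat\tau]\big),\qquad\hat\tau=\frac{\tau}{(1+y)\tau_0},$$
where $\hat\tau$ is again bounded.

*Step 4: bootstrap.* For every $\beta\ge0$ we now have a functional $\mathcal E$ with
$$\mathcal E=H_n+\nu\|\partial^{n+1}u\|_2^2+O(\varepsilon\Lambda^CE_+),\qquad|\dot{\mathcal E}|\lesssim\varepsilon^2\Lambda^CE_+ .$$
The quantity $\|u\|_2^2+\nu\|u_x\|_2^2$ is exactly conserved. By (2.3) and Lemma 3, applied with $n$ and $n+2$, we have $E_+(0)\lesssim\varepsilon^{-2A}$.

Let $\bar E$ be the supremum of $E_+$ on $[0,t]$, with $t\le RL$. As long as $\bar E\le\varepsilon^{-3A}$, we have $\Lambda\le\bar\Lambda:=\varepsilon^{-3A/(2n+3)}$, and Lemma 3 gives
$$\bar E\lesssim\bar\Lambda^C\big(\varepsilon^{-2A}+R\,\varepsilon^\sigma\bar E\big).$$
Choose $n$ so large that $\bar\Lambda^C\le\varepsilon^{-\sigma/2}$. Then $\bar E\lesssim\varepsilon^{-2A-\sigma/2}$, which closes the bootstrap. By (4.14), $\|u\|_{C^j}\lesssim\bar\Lambda^{j+2}$, and $n$ can be as large as we wish. ∎

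### 4.5. Comparison with KdV: proof of Theorem 1

Take $\vartheta=\varepsilon^{\sigma/2}$ and $k=\vartheta^{-1/C_0}$. By Proposition 2, any fixed number of derivatives of $u$ and of $u^{\rm KdV}$ are bounded by $M=\varepsilon^{-\gamma}$, with $\gamma$ arbitrarily small.

Define $\varphi$ by $\varphi_x=u$, $\varphi_t=-J(u_{xx}+F_\varepsilon(u))$ and $\varphi(0,0)=0$. In a long gas $\varepsilon\varphi$ is not small. We therefore treat the nonlocal part of $\Xi$ as a change of coordinate:
$$y=x-\varepsilon A_3\varphi(x,t),\qquad v(y,t)=u+\varepsilon(A_1u^2+A_2u_{xx}).$$
Then $\partial_y=(1-\varepsilon A_3u)^{-1}\partial_x$ and $\partial_t|_y=\partial_t+\varepsilon A_3\varphi_t\partial_y$, so only derivatives of $\varphi$ enter the equation for $v$.

To first order, the change of coordinate contributes $3\varepsilon A_3(uu_{xxx}+u_xu_{xx}+u^2u_x)$ to $v_t+K_3(v)$. This is the expression found above for $\varepsilon A_3\mathcal L(u_x\varphi)$. By (4.12) and (4.13),
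$$v_t+K_3(v)+\nu K_5(v)=O(\varepsilon^2M^C).$$

Since $\varepsilon^2L\le\varepsilon^\sigma$, the function $v$ satisfies (4.7) when $\gamma$ is small. Also $|y(0,t)|\lesssim\varepsilon M^CL$, so $v(t)\approx u(t)$ for every $t\le RL$. Apply Proposition 1 to $v$ and $u^{\rm KdV}$. Then return from $v$ to $u$, using (4.8) for $G$ and a change of variables for the two moments. The theorem follows with $c=\sigma/(16C_0)$. ∎

### 4.6. Kinetic limit: proof of Theorem 2

Convergence of Stieltjes transforms implies vague convergence of the spectral measures. By Theorem 1 it is therefore enough to treat $v=u^{\rm KdV}$. By Lemma 1 it is enough to show that every subsequential limit is admissible.

*Step 1: the conservation law.* For a multi-soliton with $\eta_j\le1$ one has $0\le v\le2$ (see [26]). Moreover $2\kappa G$ is a rational function of $\kappa^2$ that equals 1 at infinity. Its residues give
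$$G=\frac1{2\kappa}+\sum_j\frac{\eta_j\psi_j^2}{\kappa(\kappa^2-\eta_j^2)}.\tag{4.18}$$
Comparison with (4.11) gives $v=4\sum\eta_j\psi_j^2$ and $v_{xx}+3v^2=16\sum\eta_j^3\psi_j^2$. These identities yield the two moment formulas in the limit.

Taking residues in the identity $G_t=(Z_t)_x$ from (4.5) gives
$$(\psi_j^2)_t+\big((12\eta_j^2-6v)\psi_j^2\big)_x=2(\psi_j^2)_{xxx}.$$
So $f^\varepsilon$ has bounded mass and is weakly equicontinuous in $T$. Along a subsequence, $f^\varepsilon\to f$ for every $T$, and $(12\eta^2-6v)f^\varepsilon\to j$ weakly in space-time. The limits satisfy $f_T+j_X=0$ and $|j|\le12f$.

*Step 2: the limit of $W$.* For fixed $z$, the functions $W/L$, $S/L$ and $Z/L$ are uniformly Lipschitz in $(X,T)$. Along a further subsequence they converge locally uniformly to $\mathcal W$, $4\operatorname{Re}\mathcal W$ and $\mathcal Z=-\mathcal W_z$. By (4.5) and (4.18),
$$\mathcal Z_X=\frac1{2\kappa}+\int\frac{\mu\,f(d\mu)}{\kappa(\kappa^2-\mu^2)},\qquad-\mathcal Z_T=6\kappa+\int\frac{\mu\,j(d\mu)}{\kappa(\kappa^2-\mu^2)}.$$
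By (4.18), $w-\kappa$ and $c_3w-4\kappa^3$ tend to zero uniformly as $z\to i\infty$. Integration in $z$ therefore gives
$$\Gamma_0:=\operatorname{Re}\mathcal W_X=\operatorname{Re}\kappa-\int\ln\Big|\frac{\kappa+\mu}{\kappa-\mu}\Big|f(d\mu),$$
$$\Gamma_1:=-\operatorname{Re}\mathcal W_T=4\operatorname{Re}\kappa^3-\int\ln\Big|\frac{\kappa+\mu}{\kappa-\mu}\Big|j(d\mu).$$
Formulas (4.1) and (4.4) with $k=1$ give $\Gamma_0\ge0$ and $|\Gamma_1|\le V\Gamma_0$ for $|z|\le2$, with an absolute constant $V$. Letting $\delta\downarrow0$ at $\lambda=-\eta^2$, we obtain for almost every $(X,T)$ and all $\eta\in[\eta_-,1]$
$$\mathcal Kf\le\eta,\qquad|4\eta^3-\mathcal Kj|\le V(\eta-\mathcal Kf).\tag{4.19}$$

*Step 3: the velocity equation.* By (4.6),
$$S_xQ_t-S_tQ_x=8\delta\,S_x\operatorname{Re}G .$$
Jacobians of uniformly Lipschitz, uniformly convergent maps converge weakly. With (4.1) and (4.2) this gives, for $\chi\in C_c^\infty(-2,0)$,
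$$\int\chi(\lambda)\big(\Gamma_0\operatorname{Im}\mathcal Z_T+\Gamma_1\operatorname{Im}\mathcal Z_X\big)(\lambda+i\delta)\,d\lambda=O(\delta\ln(1/\delta)).$$

On the support of $\chi$, the functions $\pi^{-1}\operatorname{Im}\mathcal Z_X$ and $-\pi^{-1}\operatorname{Im}\mathcal Z_T$ are, up to $O(\delta)$, the Poisson integrals of $f$ and $j$ in the variable $\lambda=-\eta^2$. The logarithmic potentials in $\Gamma_0$ and $\Gamma_1$ are bounded harmonic functions of $z$, because $\Gamma_0\ge0$ and $|j|\le12f$. Hence the Poisson integral of $\chi\,\Gamma_i(\cdot+i\delta)$ at height $\delta$ equals $\chi(\lambda)\Gamma_i(\lambda+2i\delta)+o(1)$ uniformly. Dominated convergence as $\delta\downarrow0$ gives
$$(\eta-\mathcal Kf)\,j=(4\eta^3-\mathcal Kj)\,f .$$

Set $s=(4\eta^3-\mathcal Kj)/(\eta-\mathcal Kf)$ where the denominator is positive. Elsewhere let $s$ be a version of $dj/df$ bounded by 12. Then $j=sf$. By (4.19), $s$ is bounded and the second equation in (2.4) holds at every $\eta$. Thus $f$ is admissible. ∎

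## 5. Conclusions

The kinetic equation tested in [6] does not require exact integrability. We have proved that it governs soliton gases of every density for the generalised KdV–BBM equations at amplitude $\varepsilon$, up to KdV times $\varepsilon^{-2+\sigma}$. This is far beyond the time at which individual solitons depart from their KdV trajectories. The comparison with KdV has a power rate and allows radiation in the data. The cold-gas solution of the shock tube problem holds up to the spectral width of the two gases.

The results concern coarse-grained quantities, and we have not tracked a single tagged soliton. The exponent $c$ is small and has not been optimised. The scale $\varepsilon^{-2}$ is the inverse size of the remainder in the normal form, and we do not claim that the kinetic equation fails there. It remains open to find the time at which inelastic collisions change the macroscopic dynamics, and the collision term that then appears.
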